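\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\title{Large deviations for minimum-cost matchings with random costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of a graph $G$ independent exponential costs of rate one, and let $C(G)$ be the least cost of a perfect matching. We show that $C(K_{n,n})$ and $2C(K_{2n})$ satisfy a large deviation principle at speed $n$. They have the same convex rate function $I$, which we obtain from a system of ordinary differential equations. Such a principle was predicted for $K_{2n}$ by Malatesta, Parisi and Sicuro. We also show that $I$ has a phase transition of infinite order. It equals the first moment bound $\log(1/x)$ precisely when $x\le 1/4$, and at $x=1/4+h$ it exceeds this bound by $\exp\{-(\pi/2+o(1))/\sqrt h\}$. The same results hold for uniform $[0,1]$ costs.
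\end{abstract}

\section{Introduction}
For a number of optimization problems with independent random costs, the typical value of the optimum is known exactly. An early example is the $\zeta(3)$ limit for the minimum spanning tree, due to Frieze \cite{F85}. Much less is known about the probability that the optimum is far from its typical value. We consider this question for matchings.

Let $C(G)$ be the minimum cost of a perfect matching of $G$ when the edge costs are independent exponentials of rate one. M\'ezard and Parisi \cite{MP} predicted that $C(K_{n,n})\to\zeta(2)=\pi^2/6$ and $C(K_{2n})\to\zeta(2)/2$. Aldous \cite{A92}, \cite{A01} proved the $\zeta(2)$ limit. The exact mean of $C(K_{n,n})$ was established by Linusson and W\"astlund \cite{LW} and by Nair, Prabhakar and Sharma \cite{NPS}. W\"astlund \cite{W08}, \cite{W09} gave short proofs of both limits by attaching an extra vertex whose edges have a very small rate. Frieze and Johansson \cite{FJ} combined this device with short augmenting paths and so carried both limits over to random graphs.

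Turning to fluctuations, Talagrand \cite{T} proved concentration for the bipartite problem, and W\"astlund \cite{W10} showed that the variance of $C(K_{n,n})$ is asymptotic to $(4\zeta(2)-4\zeta(3))/n$. Recently W\"astlund \cite{W26} used the extra vertex to find a recursion for the moment generating function of $C(K_{n,n})$ at each fixed $n$. Mordant \cite{Mo} proved a central limit theorem for uniform costs, and Shkrob \cite{Sh} found the almost sure limit of the free energy at positive temperature.

Large deviations were studied by Malatesta, Parisi and Sicuro \cite{MPS}, using the non-rigorous replica and cavity methods. They predicted that $C(K_{2n})$ is close to $x$ with probability about $e^{-nL(x)}$, where $L$ is convex and $L(x)/x\to2$ as $x\to\infty$. They computed $L$ numerically from a fixed point equation. As far as we know, the existence of a rate function has remained open for both graphs.

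In this paper we prove that it exists and we determine it. For real $\tau$ and $\theta>0$, consider the following problem on $[0,\theta]$:
\begin{equation}\label{bvp}
\begin{gathered}
u'=\tau u-A,\qquad v'=B-\tau v,\qquad A'=Bu',\qquad B'=Av',\\
A(0)=B(\theta)=1,\qquad v(0)=u(\theta)=0.
\end{gathered}
\end{equation}
We will see that it has exactly one solution with $A,B>0$. Let $b(\tau,\theta)=B(0)$ and define
\[
\Lambda(\tau)=\tau\int_0^\infty b(\tau,\theta)\,d\theta\quad(\tau<1),\qquad\qquad I(x)=\sup_{\tau<1}\{\tau x-\Lambda(\tau)\}.
\]

\begin{theorem}\label{th1}
Let $X_n$ be either $C(K_{n,n})$ or $2C(K_{2n})$. Then
\begin{align*}
\Pr(X_n\le x)&=e^{-nI(x)+o(n)}\qquad\text{for }0<x<\zeta(2),\\
\Pr(X_n\ge x)&=e^{-nI(x)+o(n)}\qquad\text{for }x>\zeta(2),
\end{align*}
and $n^{-1}\log\E e^{\tau nX_n}\to\Lambda(\tau)$ for every $\tau<1$. The function $I$ is finite and convex on $(0,\infty)$, it vanishes only at $\zeta(2)$, and $I(x)/x\to1$ as $x\to\infty$.
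\end{theorem}

So the principle predicted in \cite{MPS} holds, with $L(x)=I(2x)$. The fixed point equation of \cite{MPS} corresponds to the formal case $\theta=\infty$ of \eqref{bvp}.

A given perfect matching costs at most $x$ with probability at most $x^n/n!$, and so $\Pr(C(K_{n,n})\le x)\le x^n$. This simple bound turns out to have the right exponent on a whole interval.

\begin{theorem}\label{th2}
We have $I(x)=\log(1/x)$ for $0<x\le1/4$, and $I(x)>\log(1/x)$ for $x>1/4$. If $x=1/4+h$ and $h\downarrow0$, then
\[
I(x)-\log(1/x)=\exp\left\{-\frac{\pi/2+o(1)}{\sqrt h}\right\}.
\]
\end{theorem}

In particular $I$ is not analytic. This transition does not appear in \cite{MPS}. It is related to the recovery threshold $\lambda=4$ for planted matchings, found by Moharrami, Moore and Xu \cite{MMX}. In that model a transition of infinite order in the reconstruction error was predicted by Semerjian, Sicuro and Zdeborov\'a \cite{SSZ} and proved by Ding, Wu, Xu and Yang \cite{DWXY}. We do not use these results.

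Our proofs also cover other cost distributions, including uniform $[0,1]$.

\begin{theorem}\label{th3}
Theorem \ref{th1} holds, with the same $I$ and $\Lambda$, if the costs are independent copies of a random variable $w\ge0$ such that $\Pr(w\le t)/t\to1$ as $t\downarrow0$ and $\Pr(w>t)\le e^{-t}$ for all $t\ge0$.
\end{theorem}

Some condition on the tail is needed here, since all edges at one vertex of $K_{n,n}$ cost more than $t$ with probability $\Pr(w>t)^n$.

\section{Proof of Theorem \ref{th1}}
Let $G$ be $K_{n,n}$ or $K_{2n}$ and let $d$ be its degree, so that $G$ has $nd$ edges. We rescale the costs $w_e$ to be exponential with mean $d$, and write $W$ for the minimum cost of a perfect matching. Thus $W/n$ is $X_n$ or $(1-\frac1{2n})X_n$. As $I$ and $\Lambda$ will be continuous, it suffices to treat $W/n$. Following W\"astlund \cite{W12}, we also allow incomplete matchings at a penalty:
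\[
c_\theta(M)=\sum_{e\in M}w_e+\theta(n-|M|),\qquad W_\theta=\min_Mc_\theta(M)\le W.
\]
We will prove that for all real $\tau$ and all $\theta>0$,
\begin{equation}\label{goal}
\lim_{n\to\infty}\frac1n\log\E e^{\tau W_\theta}=\Lambda_\theta(\tau):=\tau\int_0^\theta b(\tau,t)\,dt.
\end{equation}
We will then show that the tails of $W$ are obtained by letting $\theta\to\infty$.

\subsection{Outline of the proof}
The argument of \cite{FJ} has two parts. The first, which comes from \cite{W08}, \cite{W09}, attaches a vertex by edges of vanishing rate. To first order, the chance that such an edge is used is its rate times the saving that it offers. The second part matches the last few vertices along short augmenting paths, as in Frieze and Sorkin \cite{FS}. We carry out both parts after tilting the law of the costs by the exponential of the optimum.

After rescaling, every edge has the vanishing rate $1/d$, and so any vertex can serve as the extra one. Removing it and attaching it again shows that the empirical law of the savings satisfies a fixed point equation (Lemma \ref{vertex}). This is a rigorous version, with a penalty, of the tilted recursion in \cite{MPS}. The equation is equivalent to \eqref{bvp} and has one solution (Lemma \ref{unique}). We then compute the tilted probability that an edge is used (Lemma \ref{edge}), and this gives \eqref{goal}.

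It remains to remove the penalty. For the lower tail we use lack of memory (Lemma \ref{lower}). The upper tail is harder, because a failure of expansion is only exponentially unlikely and can raise the optimum by order $n$. We show that the cheap edges still expand under the tilted measure, provided that $\tau<1$ (Lemma \ref{upper}).

\subsection{Proof details}
Call a solution of \eqref{bvp} \emph{positive} if $A,B>0$ on $[0,\theta]$. For such a solution put $b=B(0)$ and
\begin{equation}\label{fg}
f=-u'=A-\tau u,\quad g=v'=B-\tau v,\qquad\text{so that}\quad f'=f(\tau-B),\quad g'=g(A-\tau).
\end{equation}
Since $f(\theta)=A(\theta)$ and $g(0)=b$, both $f$ and $g$ are positive. Hence $A$ decreases, $B$ increases and $u,v\ge0$. The derivative of $A+B-\tau uv$ is zero, and so
\begin{equation}\label{cons}
A+B-\tau uv=1+b,\qquad A(\theta)=b.
\end{equation}
Let $\rho=vA/B$ and $\sigma=uB/A$. We have $v(s)=\int_0^sB'/A\le B(s)/A(s)$, and similarly $u\le A/B$. Thus $\rho,\sigma\in[0,1]$. Put
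\begin{equation}\label{pq}
p=B'/B=A-\tau\rho,\qquad q=-A'/A=B-\tau\sigma.
\end{equation}
By \eqref{cons}, and with $\tau_+=\max\{\tau,0\}$,
\begin{equation}\label{growth}
(\log(B/A))'=p+q=1+b-\tau(\rho+\sigma-\rho\sigma)\ge1-\tau_+.
\end{equation}
Now $B/A$ runs from $b$ to $1/b$. Therefore
\begin{equation}\label{bsmall}
b\le e^{-(1-\tau_+)\theta/2}.
\end{equation}
When $\tau=0$, \eqref{growth} gives $(1+b)\theta=2\log(1/b)$, and so
\begin{equation}\label{zeta}
\int_0^\infty b(0,\theta)\,d\theta=\int_0^1\frac{2\log(1/b)}{1+b}\,db=\zeta(2).
\end{equation}

We next give \eqref{bvp} a probabilistic meaning. Fix $\Theta\ge\theta$. We use the weak topology for laws on the compact space $[0,\infty]$. Given such a law $\mu$, let $(w_j,y_j)$ be the points of a Poisson process on $[0,\Theta]\times[0,\infty]$ with intensity $dw\,\mu(dy)$. For $\beta\ge1$ let
\[
Y=\max\Big\{0,\max_j(\theta-w_j-y_j)\Big\},\qquad Y^\beta=\frac1\beta\log\Big(1+\sum_je^{\beta(\theta-w_j-y_j)}\Big).
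\]
Let $\Phi\mu$ be the law of $Y$ reweighted by $e^{-\tau Y}$ and normalized. Define $\Phi_\beta\mu$ from $Y^\beta$ in the same way. The number $\nu$ of points is Poisson with mean $\Theta$, and $0\le Y^\beta-Y\le\beta^{-1}\log(1+\nu)$. By dominated convergence, $\Phi$ and $\Phi_\beta$ are continuous and $\Phi_\beta\to\Phi$ uniformly as $\beta\to\infty$. A \emph{fixed pair} of $\Phi$ is a pair with $\mu_1=\Phi\mu_2$ and $\mu_2=\Phi\mu_1$. The following lemma is proved in Section \ref{punique}.

\begin{lemma}\label{unique}
For each real $\tau$ and $\theta>0$, \eqref{bvp} has exactly one positive solution. It depends continuously on $(\tau,\theta)$ and satisfies $A(s)=B(\theta-s)$, $u(s)=v(\theta-s)$. The only fixed pair of $\Phi$ is $(\mu^*,\mu^*)$, where $\mu^*[0,s]=B(s)$ for $0\le s\le\theta$.
\end{lemma}

Deleting one vertex may change the savings at many others. To avoid this we smooth the minimum, as in \cite{BLS}. Call an edge \emph{short} if it costs at most $\Theta$. For a subgraph $H$ of $G$ let
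\[
Z(H)=\sum_M\prod_{e\in M}e^{\beta(\theta-w_e)},
\]
where $M$ ranges over the matchings of short edges of $H$. Choose $M$ with probability proportional to its term. Vertex $i$ is then uncovered with probability
\[
\pi_i(H)=Z(H-i)/Z(H)=:e^{-\beta Y_i(H)}.
\]
We put $\pi_i(H)=0$ if $i$ is not a vertex of $H$. The next lemma is a standard property of the monomer--dimer model, see \cite{HL}, \cite{vdB}.

\begin{lemma}\label{stable}
For every vertex $i$ of $H$ we have $\sum_j|\pi_j(H)-\pi_j(H-i)|\le1$.
\end{lemma}
\begin{proof}
Let $\alpha_k$ be the probability that $i$ is matched to $k$. For $j\ne i$, conditioning on the partner of $i$ gives
\[
\pi_j(H)-\pi_j(H-i)=\sum_k\alpha_k\big(\pi_j(H-i-k)-\pi_j(H-i)\big).
\]
By induction on the number of vertices, the sum in the lemma is at most $\pi_i(H)+\sum_k\alpha_k=1$.
\end{proof}

Let $W_{\theta,\beta}=\theta n-\beta^{-1}\log Z(G)$, and let $\Q$ be the law of the costs reweighted by $e^{\tau W_{\theta,\beta}}$ and normalized. Let $V_1,V_2$ be the two sides of $K_{n,n}$. For $K_{2n}$ let both be the whole vertex set. Let $\mu_1,\mu_2$ be the empirical laws of $Y_i(G)$ over $V_1$ and $V_2$.

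\begin{lemma}\label{vertex}
Let $\mathcal N$ be a neighborhood of $(\mu^*,\mu^*)$. If $\beta$ is large enough, then $\Q((\mu_1,\mu_2)\in\mathcal N)\to1$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Fix $\beta$ and $i\in V_1$, and condition on the costs in $G-i$. Expanding $Z(G)$ according to the partner of $i$ gives
\[
Y_i(G)=\frac1\beta\log\Big(1+\sum_{j:\,w_{ij}\le\Theta}e^{\beta(\theta-w_{ij}-Y_j(G-i))}\Big).
\]
Also $W_{\theta,\beta}+Y_i(G)$ depends only on $G-i$. So under $\Q$ the conditional law of the $d$ costs at $i$ is their original product law, reweighted by $e^{-\tau Y_i(G)}$.

Let $\mu'$ be the empirical law of $Y_j(G-i)$ over the $d$ neighbors $j$ of $i$. Under the product law, the points $(w_{ij},Y_j(G-i))$ with $w_{ij}\le\Theta$ are within total variation distance $O(1/n)$ of a Poisson process with intensity $dw\,\mu'(dy)$. The weight $e^{-\tau Y_i(G)}$ has mean at least $e^{-\Theta}$ and a uniformly bounded second moment. Hence the conditional law of $Y_i(G)$ under $\Q$ is $\Phi_\beta\mu'+o(1)$, uniformly in the conditioning.

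By Lemma \ref{stable}, deleting $i$ changes each empirical law by $o(1)$, again uniformly. In particular $\mu'=\mu_2+o(1)$, and any continuous function $\psi=\psi(\mu_1,\mu_2)$ is within $o(1)$ of a function of $G-i$. So for continuous $\phi$, using the symmetry of $\Q$ in the first step,
\[
\E_\Q\Big[\psi\int\phi\,d\mu_1\Big]=\E_\Q[\psi\,\phi(Y_i(G))]=\E_\Q\Big[\psi\int\phi\,d(\Phi_\beta\mu_2)\Big]+o(1).
\]
Taking $\psi=\int\phi\,d\mu_1-\int\phi\,d(\Phi_\beta\mu_2)$ gives $\E_\Q\psi^2\to0$. The same holds with the sides exchanged. Thus every limit law of $(\mu_1,\mu_2)$ is supported on the fixed pairs of $\Phi_\beta$. As $\beta\to\infty$, every limit point of such pairs is a fixed pair of $\Phi$. Now apply Lemma \ref{unique} and compactness.
\end{proof}

Write $\langle\cdot\rangle$ for the average over the random matching $M$ of $G$. Write $F\simeq F'$ if $\lim_{\beta\to\infty}\limsup_{n\to\infty}|F-F'|=0$.

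\begin{lemma}\label{edge}
\[
\frac1n\E_\Q\langle|M|\rangle\simeq1-b,\qquad\frac1n\E_\Q\Big\langle\sum_{e\in M}w_e\Big\rangle\simeq\int_0^\theta Av\,ds.
\]
\end{lemma}
\begin{proof}
Let $\phi(w)$ be $1$ or $w$. Fix an edge $e=ij$ with $i\in V_1$, $j\in V_2$, and condition on all other costs. The saving offered by $e$ is
\[
D=\theta-\beta^{-1}\log\big(Z(G-e)/Z(G-i-j)\big)\le\theta.
\]
If $w_e=w\le\Theta$ then $Z(G)=Z(G-e)(1+e^{\beta(D-w)})$, and otherwise $Z(G)=Z(G-e)$. So the conditional density of $w_e$ under $\Q$ is $(1+O(1/n))d^{-1}(1+e^{\beta(D-w)})^{-\tau/\beta}$ on $[0,\Theta]$. Summing over the $nd$ edges,
\[
\frac1n\E_\Q\Big\langle\sum_{e\in M}\phi(w_e)\Big\rangle=\E_\Q\int_0^\Theta\phi(w)k_\beta(D-w)\,dw+o(1),\qquad k_\beta(t)=\frac{e^{\beta t}}{(1+e^{\beta t})^{1+\tau/\beta}}.
\]
With $\Q$-probability $1-O(1/n)$ the edge $e$ is not short, and then $D=\theta-Y_i(G)-Y_j(G-i)$. Lemma \ref{stable} and symmetry give $\E_\Q|\pi_j(G-i)-\pi_j(G)|\le1/d$, so we may replace $Y_j(G-i)$ by $Y_j(G)$. Given $(\mu_1,\mu_2)$, the pair $(Y_i(G),Y_j(G))$ has law $\mu_1\otimes\mu_2$, up to $O(1/n)$ in total variation. As $\beta\to\infty$ we have $k_\beta(t)\to e^{-\tau t}1_{t>0}$ in $L^1(-\infty,\theta]$. Lemma \ref{vertex} now shows that
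\[
\frac1n\E_\Q\Big\langle\sum_{e\in M}\phi(w_e)\Big\rangle\simeq\iiint_{w+y+y'\le\theta}\phi(w)e^{-\tau(\theta-w-y-y')}\,dw\,\mu^*(dy)\,\mu^*(dy').
\]
Observe that $\int_{[0,t]}e^{-\tau(t-y)}\mu^*(dy)=g(t)$, since both sides solve $h'=B'-\tau h$ with $h(0)=b$. On substituting $t=\theta-w-y'$, the triple integral becomes
\[
\int_0^\theta g(t)\int_{[0,\theta-t]}\phi(\theta-t-y')\,\mu^*(dy')\,dt.
\]
For $\phi=1$ this is $\int gA=\int B'=1-b$. For $\phi(w)=w$ it is $\int_0^\theta g(t)\int_t^\theta A(s)\,ds\,dt=\int Av$.
\end{proof}

\begin{lemma}\label{capped}
Equation \eqref{goal} holds. The function $\Lambda_\theta$ is differentiable on $\mathbb R$, with
\begin{equation}\label{deriv}
\Lambda_\theta'(\tau)=\theta b+\int_0^\theta Av\,ds.
\end{equation}
\end{lemma}
\begin{proof}
Keep $\Theta$ fixed and let $0\le\theta\le\Theta$. Let $N$ be the number of short edges. The entropy of $M$ is at most $N$, and so
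\begin{equation}\label{sandwich}
W_{\theta,\beta}\le W_\theta\le\langle c_\theta(M)\rangle\le W_{\theta,\beta}+N/\beta.
\end{equation}
Let $W^{(t)}=(1-t)W_\theta+tW_{\theta,\beta}$ for $t\in[0,1]$. Changing one cost changes $W^{(t)}$ by at most $\Theta+1$. So under the tilt $e^{\tau W^{(t)}}$ the mean of $N$ is at most $e^{|\tau|(\Theta+1)}\Theta n$. Differentiating in $t$, we find that
\[
F_n(\tau,\theta):=\frac1n\log\E e^{\tau W_{\theta,\beta}}=\frac1n\log\E e^{\tau W_\theta}+O(1/\beta),
\]
uniformly in $n$. In particular $F_n(\tau,0)\simeq0$. For $\theta>0$, Lemma \ref{edge} and \eqref{sandwich} give
\[
\partial_\theta F_n=\frac\tau n\E_\Q\langle n-|M|\rangle\simeq\tau b,\qquad
\partial_\tau F_n=\frac1n\E_\Q W_{\theta,\beta}\simeq\theta b+\int_0^\theta Av\,ds.
\]
For bounded $\tau$, both derivatives are bounded uniformly in $n$, $\beta$ and $\theta$. So by Fatou's lemma we may integrate these relations. The first gives \eqref{goal}. The second gives \eqref{deriv}, because its right side is continuous in $\tau$.
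\end{proof}

We now compare $W$ with $W_\theta$, starting with the lower tail.

\begin{lemma}\label{lower}
If $0<\e\le1$ and $x>0$, then $\Pr(W\le\e n)\ge(\e/12)^n$ and
\[
\Pr(W\le(x+\e)n)\ge(\e/12)^{xn/\theta}\,\Pr(W_\theta\le xn).
\]
\end{lemma}
\begin{proof}
Consider $K_{m,m}$ or $K_{2m}$ with independent exponential costs of mean $d$. Repeatedly match the first free vertex to its cheapest free neighbor. When $r$ pairs remain, the next cost is exponential with rate at least $r/(2n)$. So it is at most $\e n/m$ with conditional probability at least $\e r/(4m)$. The total is therefore at most $\e n$ with probability at least $(\e/4)^mm!/m^m\ge(\e/12)^m$. The case $m=n$ is the first claim.

Now let $M$ be a matching and let $S$ be its set of $2m$ uncovered vertices. Then $M$ minimizes $c_\theta$ if and only if no exchange along a single alternating path or cycle improves it. An alternating path that contains an edge inside $S$ consists of that edge alone. So the condition for optimality is that all edges inside $S$ cost at least $\theta$, together with a condition on the other edges.

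Condition on the optimal $M$ and on the costs of the edges not inside $S$. By lack of memory, the variables $w_e-\theta$ for $e$ inside $S$ are independent exponentials of mean $d$. Hence $W\le W_\theta+\e n$ with conditional probability at least $(\e/12)^m$. Finally, $m\le W_\theta/\theta$.
\end{proof}

The corresponding statement for the upper tail is proved in Section \ref{pupper}.

\begin{lemma}\label{upper}
Let $0<\tau<1$ and $x,\e>0$. There exists $\theta$ such that for all large $n$,
\[
\E e^{\tau\min\{W,xn\}}\le2e^{\e n}\,\E e^{\tau W_\theta}.
\]
\end{lemma}

We can now finish the proof of Theorem \ref{th1}. By \eqref{bsmall}, $\Lambda$ is finite on $(-\infty,1)$, and it is convex as the limit of the $\Lambda_\theta$. Dominated convergence and \eqref{zeta} give $\Lambda'(0)=\zeta(2)$. So the convex function $I$ vanishes at $\zeta(2)$ and is positive elsewhere. Its defining supremum may be restricted to $\tau\le0$ if $x<\zeta(2)$, and to $\tau\ge0$ if $x>\zeta(2)$. In the second case $\tau x-\Lambda(\tau)\le I(x)\le x$ for all $\tau<1$, and so $I(x)/x\to1$.

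The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} says that if the limit in \eqref{goal} is finite and differentiable on $\mathbb R$, then $W_\theta/n$ satisfies a large deviation principle with rate function $I_\theta(x)=\sup_{\tau\in\mathbb R}\{\tau x-\Lambda_\theta(\tau)\}$. In particular, for every $\e>0$,
\begin{equation}\label{GE}
\liminf_{n\to\infty}\frac1n\log\Pr(|W_\theta/n-x|<\e)\ge-I_\theta(x).
\end{equation}
Note also that $\Lambda_\theta'(0)$ increases to $\zeta(2)$ as $\theta\to\infty$.

Suppose that $0<x<\zeta(2)$. For $\tau\le0$ we have $\Pr(W\le xn)\le\Pr(W_\theta\le xn)\le e^{-\tau xn}\E e^{\tau W_\theta}$. Using \eqref{goal} and letting $\theta\to\infty$ gives $\limsup n^{-1}\log\Pr(W\le xn)\le-I(x)$. With the first claim of Lemma \ref{lower}, this shows that $I$ is finite, and hence continuous, on $(0,\infty)$. For large $\theta$ we have $x<\Lambda_\theta'(0)$, and then $I_\theta(x)\le I(x)$ because $\Lambda_\theta\ge\Lambda$ on $(-\infty,0]$. So \eqref{GE} and Lemma \ref{lower} give
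\[
\liminf_{n\to\infty}\frac1n\log\Pr(W\le(x+2\e)n)\ge-I(x)-\frac{x+\e}\theta\log\frac{12}\e.
\]
We let $\theta\to\infty$, replace $x$ by $x-2\e$, and let $\e\to0$. This proves the lower tail estimate.

Suppose next that $x>\zeta(2)$. Since $\Lambda_\theta\le\Lambda$ on $[0,1)$, Lemma \ref{upper} and Markov's inequality give $\Pr(W\ge xn)\le e^{-nI(x)+o(n)}$. The reverse bound will follow from $W\ge W_\theta$, \eqref{GE} and the continuity of $I$, once we show that
\[
\limsup_{\theta\to\infty}I_\theta(x)\le I(x).
\]
With probability $e^{-\theta n}$ every edge costs more than $\theta$, and so $\Lambda_\theta(\tau)\ge(\tau-1)\theta$. Hence for large $\theta$ the supremum defining $I_\theta(x)$ may be restricted to $[0,1+\e]$. Choose a finite subset of $[0,1)$ that contains a point $\tau'\in[\tau-2\e,\tau]$ for each $\tau$ in this interval. As $\Lambda_\theta$ is increasing, $\tau x-\Lambda_\theta(\tau)\le\tau'x-\Lambda_\theta(\tau')+2\e x$. It follows that $\limsup_\theta I_\theta(x)\le I(x)+2\e x$, as required.

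Because $I$ is continuous and strictly monotone on each side of $\zeta(2)$, the two tail estimates give the large deviation principle with rate function $I$. Varadhan's lemma \cite[Theorem 4.3.1]{DZ} and convex duality then give
\[
\frac1n\log\E e^{\tau W}\to\sup_x\{\tau x-I(x)\}=\Lambda(\tau),
\]
provided that $\E e^{\gamma\tau W}\le e^{O(n)}$ for some $\gamma>1$. This is clear for $\tau\le0$. For $0<\tau<1$ we use Pr\'ekopa's theorem \cite{P} that marginals of log-concave functions are log-concave. Since $W$ is a concave function of the costs, $\Pr(W\ge t)$ is log-concave in $t$. Thus $\Pr(W\ge xn)\le\Pr(W\ge x_0n)^{x/x_0}$ for $x\ge x_0$, and it is enough to choose $x_0>\zeta(2)$ with $I(x_0)>\tau x_0$. This proves Theorem \ref{th1}, subject to Lemmas \ref{unique} and \ref{upper}.

\subsection{Proof of Lemma \ref{unique}}\label{punique}
Given $\mu$, let $A(s)=\mu[0,\theta-s]$. For $0\le s\le\theta$, the event $Y\le s$ says that no point has $w_j+y_j<\theta-s$. This has probability $\exp\{-\int_s^\theta A\}$. Hence $\Phi\mu$ has an atom $g(0)$ at zero and density $gA$ on $(0,\theta)$, where
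\begin{equation}\label{gform}
g(s)=\text{const}\cdot\exp\Big\{-\tau s-\int_s^\theta A\Big\}.
\end{equation}
Let $B$ be the distribution function of $\Phi\mu$ and let $v(s)=\int_0^sg$. Then $(B-g)'=\tau g$ and $B(0)=g(0)$. Therefore
\[
v'=B-\tau v,\qquad B'=Av',\qquad v(0)=0,\qquad B(\theta)=1.
\]
Conversely, these equations imply \eqref{gform} for $g=v'$, and so they determine $B$ from $A$. They form half of \eqref{bvp}, and the other half is their image under $s\mapsto\theta-s$. So fixed pairs of $\Phi$ correspond exactly to positive solutions, through $B(s)=\mu_1[0,s]$ and $A(s)=\mu_2[0,\theta-s]$.

The atom of $\Phi\mu$ is at least $e^{-(1+|\tau|)\theta}$. Also $b\le A,B\le1$ and $0\le u,v\le1/b$. It follows that the positive solutions form a compact set when $(\tau,\theta)$ ranges over a compact set. Continuity will therefore follow from uniqueness. So will the symmetry, since the reflection of a solution is a solution.

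\medskip\noindent{\bf Case 1: $\tau\ge0$.} We use monotonicity, as is done for $\tau=0$ in \cite{W12}. From $B=g+\tau v$ and \eqref{gform} we get
\[
(\Phi\mu)[0,s]=\exp\Big\{-\int_s^\theta r_A\Big\},\qquad r_A(s)=\frac{A(s)}{1+\tau\int_0^s\exp\{\tau(s-t)-\int_t^sA\}\,dt}.
\]
If $A$ is increased then so is $r_A$, strictly at each point where the increase of $A$ is strict. Thus $\Phi$ reverses the stochastic order. Iterating $\Phi^2$ from the point masses at $0$ and $\infty$ gives its least and greatest fixed points $\mu^-,\mu^+$. These are exchanged by $\Phi$, so they form a fixed pair. By \eqref{cons} they have the same atom at zero. Hence their functions $r_A$ have the same integral. Since their functions $A$ are ordered and continuous, $\mu^-=\mu^+$. So there is exactly one fixed pair.

\medskip\noindent{\bf Case 2: $\tau=-\lambda\le0$.} With $A(0)=1$ and $v(0)=0$, the differential equations define a map $(B(0),u(0))\mapsto(B(\theta),u(\theta))$. We show that its Jacobian is nonsingular at every positive solution. Compactness and the implicit function theorem then imply that the number of positive solutions is finite and locally constant for $\tau\in(-\infty,0]$. By Case 1 this number is one.

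Let $(\dot A,\dot B,\dot u,\dot v)$ solve the linearized equations, with $\dot A(0)=\dot v(0)=\dot B(\theta)=\dot u(\theta)=0$. By the conservation law, $\dot A+\dot B+\lambda(v\dot u+u\dot v)$ is a constant $-c$, and we may assume that $c\ge0$. Thus $\dot B(0)=\dot A(\theta)=-c$. Put
\[
U_1=\dot u-\dot A/B,\qquad U_2=\dot v-\dot B/A,\qquad\xi=-g\dot A/B-f\dot B/A.
\]
Linearizing $A'=Bu'$ and $B'=Av'$ gives $U_1'=-(A/B)\xi$ and $U_2'=(B/A)\xi$. Substituting $f=A+\lambda u$ and $g=B+\lambda v$ gives $\xi=c+\lambda(vU_1+uU_2)$. Hence
\begin{align*}
U_1(s)&=c+\int_s^\theta\frac AB\big(c+\lambda(vU_1+uU_2)\big),\\
U_2(s)&=c+\int_0^s\frac BA\big(c+\lambda(vU_1+uU_2)\big).
\end{align*}
This has the form $U=cF+\mathcal KU$, where $F$ is positive and the linear operator $\mathcal K$ preserves nonnegativity. By \eqref{pq} we have $\lambda(\rho+\sigma)\le p+q=(\log(B/A))'$. Therefore
\[
\mathcal K\left(\frac AB,\frac BA\right)\le\left(\frac AB-b,\ \frac BA-b\right)\le(1-b^2)\left(\frac AB,\frac BA\right).
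\]
So $\mathcal K$ is a contraction in the corresponding weighted supremum norm, and $U=c\sum_{k\ge0}\mathcal K^kF\ge0$.

On the other hand, $\dot u'=\tau\dot u-\dot A$ and \eqref{fg} give $(\dot u/f)'=BU_1/f$. Since $\dot u(0)=U_1(0)$ and $\dot u(\theta)=0$,
\[
\frac{U_1(0)}{f(0)}+\int_0^\theta\frac{BU_1}f=0.
\]
This forces $U_1\equiv0$. Then $\dot u(0)=0$ and $\dot B(0)=-c=-U_1(\theta)=0$, so the Jacobian is nonsingular. \qed

\subsection{Proof of Lemma \ref{upper}}\label{pupper}
Here $\Q$ denotes the law of the costs reweighted by $e^{\tau\min\{W,xn\}}$ and normalized. Let $\eta=(1-\tau)/34$, and let $K=K(\tau,x)$ be a large constant. We claim that for large $n$ the following both hold with $\Q$-probability at least $1/2$.
\begin{itemize}
\item[(a)] Every set $S$ of $a\le\eta n$ vertices is joined to at least $16a$ vertices outside $S$ by edges of cost at most $h_a=K\log(en/a)$.
\item[(b)] Any two disjoint sets of at least $\eta n$ vertices each, on opposite sides if $G=K_{n,n}$, are joined by an edge of cost at most $K$.
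\end{itemize}
If (a) fails, there are sets $S,T$ of sizes $a$ and $16a$ such that every edge from $S$ to the complement of $S\cup T$ costs more than $h_a$. There are at least $a(d-17a)$ such edges. So for fixed $S,T$ this event has probability at most $e^{-(1-17\eta)ah_a}$ under the original law.

By lack of memory, conditioning on the event is the same as adding $h_a$ to each of these costs. A matching contains at most $a$ of the edges, so this increases $\min\{W,xn\}$ by at most $ah_a$. The $\Q$-probability of the event is therefore at most
\[
e^{-(1-17\eta)ah_a}e^{\tau ah_a}=(en/a)^{-(1-\tau)Ka/2}.
\]
There are at most $\binom{2n}a\binom{2n}{16a}\le(en/a)^{17a}$ choices for $S,T$. If $K\ge38/(1-\tau)$, then (a) fails with $\Q$-probability at most $\sum_{a\ge1}e^{-2a}<1/4$.

The density of $\Q$ is at most $e^{xn}$. So (b) fails with $\Q$-probability at most $e^{xn}9^ne^{-K\eta^2n/2}$, which is $o(1)$ for large $K$. This proves the claim.

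Assume (a) and (b). Let $M$ minimize $c_t$, and suppose that $m=n-|M|\ge1$. Split the uncovered vertices into two sets $S_0,T_0$ of size $m$, according to their sides if $G=K_{n,n}$. We grow two disjoint alternating forests from these sets.

Suppose that the latest layers $S_\ell,T_\ell$ have size $a=2^\ell m\le\eta n$. Fewer than $8a$ vertices have been used so far. One at a time, choose $2a$ unused edges of $M$, each with an end joined to $S_\ell$ at cost at most $h_a$. Let $S_{\ell+1}$ consist of their other ends. Then do the same for $T_\ell$. Fewer than $16a$ vertices are used before any one choice, and every unused vertex lies in an unused edge of $M$. So (a) makes every choice possible.

When the layers are larger than $\eta n$, we join them by (b). This produces an augmenting path. There are at most $1+\log_2(n/m)\le\frac32\log(en/m)$ rounds, so its edges outside $M$ cost at most
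\[
K+3K\log^2(en/m)\le4K\log^2(en/m).
\]
Since $M$ is optimal, this is at least $t$. Hence $m\le n\exp\{1-\sqrt{t/(4K)}\}$.

Now $W_t$ is continuous and piecewise linear in $t$, it has slope $m$, and it equals $W$ for large $t$. So
\[
W-W_\theta\le n\int_\theta^\infty\exp\{1-\sqrt{t/(4K)}\}\,dt\le\e n
\]
if $\theta$ is a large enough constant. The event that (a) and (b) hold contributes at least half of $\E e^{\tau\min\{W,xn\}}$, and on it $e^{\tau\min\{W,xn\}}\le e^{\e n}e^{\tau W_\theta}$. This proves the lemma, and with it Theorem \ref{th1}. \qed

\section{Proof of Theorem \ref{th2}}
Throughout this section $\tau=-\lambda<0$. Let
\[
\Delta(\lambda)=-1-\log\lambda-\Lambda(-\lambda),\qquad J(\lambda,\theta)=\int_0^\theta AB\,ds.
\]

\subsection{Outline of the proof}
The function $\Delta$ measures the error in the first moment bound. We first write it as an integral of $J$. Lemma \ref{Jlem} estimates $J$ for large $\theta$, and the theorem then follows by taking Legendre transforms. The threshold comes from the middle of the interval $[0,\theta]$. When $A$ and $B$ are small there, \eqref{bvp} reduces approximately to $z'=2\sqrt\lambda\cosh z-\lambda$. This equation has a stationary point exactly when $\lambda\ge4$. For $\lambda=4-\e$ its solution takes time about $\pi/(2\sqrt\e)$ to escape from zero.

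\subsection{Proof details}
In $K_{n,n}$, the greedy matching and the sum over all perfect matchings give
\[
\prod_{r=1}^n\frac r{r+\lambda n}\le\E e^{-\lambda W}\le\frac{n!}{(1+\lambda n)^n}.
\]
So Theorem \ref{th1} implies that
\begin{equation}\label{Dbound}
0\le\Delta(\lambda)\le\log(1+1/\lambda).
\end{equation}
Since $\lambda v=g-B$ and $\int gA=1-b$, we have $\lambda\int Av=1-b-J$. In particular $0\le J\le1$. Equation \eqref{deriv} becomes $\Lambda_\theta'(-\lambda)=\theta b+(1-b-J)/\lambda$. Integrating and using \eqref{bsmall}, we get for $0<\lambda_1<\lambda_2$,
\begin{equation}\label{Dint}
\Delta(\lambda_1)-\Delta(\lambda_2)=\lim_{\theta\to\infty}\int_{\lambda_1}^{\lambda_2}\frac{J(\lambda,\theta)}\lambda\,d\lambda.
\end{equation}

\begin{lemma}\label{Jlem}
\begin{itemize}
\item[(i)] If $\lambda\ge4$, then $J(\lambda,\theta)\to0$ as $\theta\to\infty$.
\item[(ii)] As $\e\downarrow0$, both $\liminf_{\theta\to\infty}J(4-\e,\theta)$ and $\limsup_{\theta\to\infty}J(4-\e,\theta)$ are $\exp\{-(2\pi+o(1))/\sqrt\e\}$.
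\end{itemize}
\end{lemma}

By \eqref{Dint}, $\Delta$ is nonincreasing. By (i) it is constant on $[4,\infty)$, and by \eqref{Dbound} the constant is zero. Part (ii) and Fatou's lemma, used in both directions, then give
\begin{equation}\label{Dasy}
\Delta(4-\e)=\exp\{-(2\pi+o(1))/\sqrt\e\}.
\end{equation}
In particular $\Delta(\lambda)>0$ for all $\lambda<4$.

Let $\psi(t)=t-1-\log t\ge0$, and put
\[
R_x(\lambda)=-\lambda x-\Lambda(-\lambda)+\log x=\Delta(\lambda)-\psi(\lambda x).
\]
This is concave in $\lambda$. We have $I(x)+\log x\ge\sup_{\lambda>0}R_x(\lambda)$, with equality if $x<\zeta(2)$.

If $x<1/4$, then $R_x$ has a local maximum of zero at $\lambda=1/x>4$. By concavity this is its global maximum, so $I(x)=\log(1/x)$. The case $x=1/4$ follows by continuity. If $x>1/4$, then $I(x)+\log x\ge R_x(1/x)=\Delta(1/x)>0$.

Finally let $x=1/4+h$, so that $1/x=4-16h+O(h^2)$. Fix $\gamma>0$ and let $\lambda_1=4-16(1+\gamma)h$. Then $\psi(\lambda_1x)=(8+o(1))\gamma^2h^2$, so \eqref{Dasy} shows that $R_x(\lambda_1)<0$ for small $h$. Since $\lambda_1<1/x$ and $R_x(1/x)>0$, concavity gives $R_x<0$ on $(0,\lambda_1]$. Hence
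\[
\Delta(1/x)\le I(x)+\log x\le\Delta(\lambda_1).
\]
Theorem \ref{th2} now follows from \eqref{Dasy}, as $\gamma$ is arbitrary.

\subsection{Proof of Lemma \ref{Jlem}}
We measure time $t\in[0,\theta/2]$ from the midpoint of $[0,\theta]$. By Lemma \ref{unique}, at $t=0$ we have $u=v$ and $A=B=a$, say. Thus $A\le a\le B$ for $t\ge0$, and $J=2\int_0^{\theta/2}AB\,dt$. By \eqref{pq}, $AB\le Aq=-A'$. So for any $t_0\in[0,\theta/2]$,
\begin{equation}\label{Jup}
J\le2\int_0^{t_0}AB\,dt+2A(t_0).
\end{equation}
Write $p=\kappa e^{-z}$ and $q=\kappa e^z$. Then $\kappa^2=fg$ and $e^{2z}=fB^2/(gA^2)$, and \eqref{fg} gives
\begin{equation}\label{zeq}
z'=2\kappa\cosh z-\lambda-\frac{A+B}2,\qquad z(0)=0,\qquad(\log\kappa^2)'=A-B\le0.
\end{equation}
By \eqref{cons}, $\lambda\rho\sigma=\lambda uv=1+b-A-B$. Now $\kappa^2=pq\ge\lambda^2\rho\sigma$, and $\kappa(0)=a+\sqrt{\lambda(1+b-2a)}$. It follows that for all $t\ge0$,
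\begin{equation}\label{kappa}
\kappa^2\ge\lambda(1-2B),\qquad\kappa\le\sqrt\lambda\,(1+b/2)-(\sqrt\lambda-1)a.
\end{equation}
We also need the following fact:
\begin{equation}\label{escape}
\text{if $\theta\to\infty$ and $a$ stays bounded away from zero, then $z(\theta/2)\to\infty$.}
\end{equation}
Indeed, \eqref{growth} gives $B/A\ge e^t$, and so $B-A\ge a(1-e^{-t})$. By \eqref{zeq}, $\kappa(\theta/2)\to0$. But at this endpoint $u=0$ and $B=1$, so that $\kappa e^z=q=1$.

\medskip\noindent(i) Suppose that $a$ stays bounded away from zero along a sequence $\theta\to\infty$. Since $b\to0$ and $2\le\sqrt\lambda\le\lambda/2$, \eqref{kappa} shows that for large $\theta$ we have $2\kappa<\lambda$ throughout. Then $z'<0$ whenever $z=0$, so $z$ never becomes positive. This contradicts \eqref{escape}. Hence $a\to0$, and $J\le2a$ by \eqref{Jup}.

\medskip\noindent(ii) Let $\lambda=4-\e$ with $\e$ small, and take $\theta$ so large that $b\le\e^2$. By \eqref{kappa}, $\kappa\le2-\e/4+O(\e^2)\le2$ throughout. Let $t_0\ge0$ be the first time at which $B\ge\e^2$. On $[0,t_0)$ we have $\kappa=2-\e/4+O(\e^2)$, and so \eqref{zeq} gives
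\[
z'\ge(1-O(\e))(2z^2+\e/2).
\]
Thus $z\ge0$ on $[0,t_0]$, and
\[
t_0\le(1+O(\e))\int_0^\infty\frac{dz}{2z^2+\e/2}=(1+O(\e))\frac\pi{2\sqrt\e}.
\]
On this interval $(\log B)'=p\le2$. Therefore
\begin{equation}\label{alow}
a\ge\e^2e^{-2t_0}\ge\exp\{-(\pi+o(1))/\sqrt\e\}.
\end{equation}
As $q\le1+\lambda\le5$, we have $AB\ge a^2e^{-5t}$. So $J\ge a^2/3$ for $\theta\ge2$, which is the required lower bound.

For the upper bound, \eqref{alow} and \eqref{escape} show that for large $\theta$ there is a first time $t_1$ at which $z=\e^{1/4}$. At that time
\[
0\le z'\le4(\cosh z-1)+\e-B/2,
\]
and so $B(t_1)=O(\sqrt\e)$. Since $B$ is increasing, \eqref{kappa} gives $p=\kappa e^{-z}\ge2-O(\e^{1/4})$ on $[0,t_1]$. Also $z'\le(1+O(\sqrt\e))(2z^2+\e/2)$ whenever $0\le z\le\e^{1/4}$. Hence
\[
t_1\ge(1-o(1))\int_0^{\e^{1/4}}\frac{dz}{2z^2+\e/2}=(1-o(1))\frac\pi{2\sqrt\e},
\]
and
\[
a\le\exp\Big\{-\int_0^{t_1}p\Big\}\le\exp\{-(\pi-o(1))/\sqrt\e\}.
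\]
In particular $a<\e^2$, so that $B(t_0)=\e^2$. On $[0,t_0]$ we have $(\log AB)'=-2\kappa\sinh z\le0$, and so $AB\le a^2$. Now \eqref{Jup} gives
\[
J\le2a^2(t_0+\e^{-2})\le\exp\{-(2\pi-o(1))/\sqrt\e\}.
\]
This proves the lemma. \qed

\section{Proof of Theorem \ref{th3}}
By the quantile coupling, we can write each new cost as $\phi(w_e/d)$, where $\phi$ is nondecreasing, $\phi(t)\le t$, and $\phi(t)/t\to1$ as $t\downarrow0$. Let $\widehat W$ be $d$ times the new optimum. Fix $\theta$ and $\e$. For large $n$ we have $d\,\phi(w/d)\ge(1-\e)\min\{w,\theta\}$ for all $w\ge0$, and so
\[
(1-\e)W_\theta\le\widehat W\le W.
\]
The second inequality gives the upper bound for the upper tail and the lower bound for the lower tail. In the proof of Theorem \ref{th1}, the other two bounds used only $W\ge W_\theta$. So they follow for $\widehat W$ from the first inequality and the continuity of $I$. The same two inequalities, with \eqref{goal}, give $n^{-1}\log\E e^{\tau\widehat W}\to\Lambda(\tau)$ for $\tau<1$. \qed

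\section{Final remarks}
We have determined both tails of the minimum matching cost on the exponential scale. Strict convexity of the rate function is also expected in \cite{MPS}. We have proved only convexity, and it would be interesting to know whether $1/4$ is the only point of $(0,\infty)$ at which $I$ fails to be analytic. One can ask the same questions for the minimum 2-factor and the travelling salesperson problem. The main step that we do not know how to extend is Case 2 of Lemma \ref{unique}.

\begin{thebibliography}{99}
\bibitem{A92} D. Aldous, Asymptotics in the random assignment problem, \emph{Probab. Theory Related Fields} 93 (1992).
\bibitem{A01} D. Aldous, The $\zeta(2)$ limit in the random assignment problem, \emph{Random Structures Algorithms} 18 (2001).
\bibitem{vdB} J. van den Berg, On the absence of phase transition in the monomer-dimer model, in \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
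\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez, Matchings on infinite graphs, \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd edition, Springer, 1998.
\bibitem{DWXY} J. Ding, Y. Wu, J. Xu and D. Yang, The planted matching problem: sharp threshold and infinite-order phase transition, arXiv:2103.09383.
\bibitem{F85} A. Frieze, On the value of a random minimum spanning tree problem, \emph{Discrete Appl. Math.} 10 (1985).
\bibitem{FJ} A. Frieze and T. Johansson, Minimum-cost matching in a random graph with random costs, arXiv preprint, 2015.
\bibitem{FS} A. Frieze and G. Sorkin, The probabilistic relationship between the assignment and asymmetric traveling salesman problems, \emph{SIAM J. Comput.} 36 (2007).
\bibitem{HL} O. Heilmann and E. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972).
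\bibitem{LW} S. Linusson and J. W\"astlund, A proof of Parisi's conjecture on the random assignment problem, \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{MPS} E. Malatesta, G. Parisi and G. Sicuro, Fluctuations in the random-link matching problem, arXiv:1905.08529.
\bibitem{MP} M. M\'ezard and G. Parisi, Replicas and optimization, \emph{J. Physique Lett.} 46 (1985).
\bibitem{MMX} M. Moharrami, C. Moore and J. Xu, The planted matching problem: phase transitions and exact results, arXiv:1912.08880.
\bibitem{Mo} G. Mordant, A central limit theorem for the random assignment problem, arXiv:2608.05123.
\bibitem{NPS} C. Nair, B. Prabhakar and M. Sharma, Proofs of the Parisi and Coppersmith--Sorkin random assignment conjectures, \emph{Random Structures Algorithms} 27 (2005).
\bibitem{P} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973).
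\bibitem{SSZ} G. Semerjian, G. Sicuro and L. Zdeborov\'a, Recovery thresholds in the sparse planted matching problem, arXiv:2005.11274.
\bibitem{Sh} J. Shkrob, Free energy of the bipartite random assignment problem, arXiv:2611.30801.
\bibitem{T} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. IH\'ES} 81 (1995).
\bibitem{W08} J. W\"astlund, Random matching problems on the complete graph, \emph{Electron. Commun. Probab.} 13 (2008).
\bibitem{W09} J. W\"astlund, An easy proof of the $\zeta(2)$ limit in the random assignment problem, \emph{Electron. Commun. Probab.} 14 (2009).
\bibitem{W10} J. W\"astlund, The mean field traveling salesman and related problems, \emph{Acta Math.} 204 (2010).
\bibitem{W12} J. W\"astlund, Replica symmetry of the minimum matching, \emph{Ann. of Math.} 175 (2012).
\bibitem{W26} J. W\"astlund, Moment generating functions in combinatorial optimization: bipartite matching, arXiv:2602.07563.
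\end{thebibliography}
\end{document}
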